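\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\uR}{{}^*\mathbb R}
\newcommand{\uC}{{}^*\mathbb C}
\newcommand{\ind}{\mathbf 1}

\title{Product sets and convolution in discrete linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the product $BA$ of two finite subsets of a discrete subgroup of $\GL_d(\R)$ has at least $|A||B|/M$ elements, up to a power of $\log(2|A||B|)$. Here $M$ is the size of the largest intersection of a bounded power of $AA^{-1}$ with a virtually solvable subgroup, and all constants depend only on $d$. In particular, if $|A^2|\le K|A|$, then a bounded power of $AA^{-1}$ contains $|A|/K$ elements of a virtually solvable subgroup, up to logarithms. The power of $K$ is sharp. The conclusion is nontrivial for all $K\le|A|^{1-\varepsilon}$, whereas the inverse theorems of Chang, Breuillard--Green--Tao and Pyber--Szab\'o require $K$ to be a small power of $|A|$. The result follows from an $\ell^2$ convolution inequality in which the norms of the matrices play no role. We also give an application to random walks.
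\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:main}

Can a finite set $A$ of matrices in $\SL_d(\Z)$ have far fewer than $|A|^2$ pairwise products if no large solvable structure is present? The known inverse theorems rule this out when the number of products is close to $|A|$. They leave open the rest of the range, from $|A|^{1+\delta}$ to $|A|^{2-\varepsilon}$.

More precisely, let $\Gamma$ be a discrete subgroup of $\GL_d(\R)$, and let $A\subseteq\Gamma$ be a finite set with
\begin{equation}\label{eq:doubling}
|A^2|\le K|A|.
\end{equation}
A set of free generators satisfies \eqref{eq:doubling} with $K=|A|$. If we multiply such a set by a geometric progression of length $p$ which commutes with it, we obtain an example with $K$ of order $|A|/p$. Thus one can hope to find at most about $|A|/K$ elements of a solvable subgroup among the short words in $A$.

In Theorem~\ref{thm:product} we show that this many can always be found, up to a power of $\log|A|$. We obtain this from Theorem~\ref{thm:convolution}, which bounds the convolution of two arbitrary finitely supported functions on $\Gamma$.

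For small $K$, much is known. Chang \cite{Chang} proved that a subset of $\SL_3(\Z)$ either satisfies $|A^3|>|A|^{1+\delta}$ or has $|A|^{1-\varepsilon}$ elements in a coset of a nilpotent subgroup, where $\delta=\delta(\varepsilon)$. In every dimension, Breuillard, Green and Tao \cite{BGT} showed that \eqref{eq:doubling} allows one to cover $A\subseteq\GL_d(\C)$ by $(2K)^{c(d)}$ cosets of a nilpotent subgroup. Pyber and Szab\'o obtained a polynomial inverse theorem over arbitrary fields; see \cite{PS}. These statements carry no information once $K\ge|A|^{1/c(d)}$.

The exponent $2$ has been reached in negative curvature. Razborov \cite{Razborov} proved that $|A^3|\ge|A|^2/(\log|A|)^{O(1)}$ for a subset of a virtually free group, such as $\SL_2(\Z)$, unless $A$ generates a virtually cyclic group. The main part of his proof estimates the number of collisions in product sets, with periodic words as the obstruction. Safin \cite{Safin} removed the logarithm for free groups, and Delzant and Steenbock \cite{DS} treated groups acting on trees and hyperbolic spaces. Their arguments depend on thin triangles, which are not available in higher rank.

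A different source of lower bounds for product sets is the rapid decay property, which goes back to Haagerup \cite{Haagerup}. As Sapir \cite{Sapir} observed, it gives $|BA|\ge|A||B|/P(r)$, where $P$ is a polynomial and $A$ lies in the word ball of radius $r$. Lafforgue \cite{Lafforgue} established this property for cocompact lattices in $\SL_3(\R)$ and $\SL_3(\C)$. Ma, Tiwari and Yu \cite{MTY} recently proved a version with $e^{o(r)}$ in place of $P(r)$ for cocompact lattices of any rank. However, the radius of a finite set is not controlled by its cardinality, so no estimate of this form answers our question. Moreover, $\SL_d(\Z)$ does not have rapid decay for $d\ge3$.

Our approach is to compare a nonnegative matrix with its powers. We expand a bounded power of a compressed convolution operator as a sum over walks. We then select a family of walks which retains the operator norm up to logarithms, and in which all walks are distributed in nearly the same way among semialgebraic sets. The selection combines the Cotlar--Stein lemma with the pairing step of Megiddo's multidimensional search \cite{Megiddo}. Next, we show that two selected walks with the same increments differ by an element of a fixed virtually solvable group. This is a uniform version of Furstenberg's argument with invariant measures \cite{Furstenberg}, as used by Shalom \cite{Shalom}. It is related to the uniform forms of the Tits alternative in \cite{EMO,BG,BB}, from which we take the idea of comparing norms with eigenvalues of short words. Finally, Cauchy--Schwarz bounds the norm of the selected family. When the increments determine the walk, this last step is due to Ma, Tiwari and Yu \cite[Lemma~2.2]{MTY}.

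\subsection*{Product sets, energy, and solvable subgroups}

Throughout, $\Gamma$ is a discrete subgroup of $\GL_d(\R)$, the sets $A,B\subseteq\Gamma$ are finite and nonempty, and logarithms are to base $2$. We do not assume that $\Gamma$ is finitely generated or Zariski dense. Write
\[
BA=\{ba:b\in B,\ a\in A\},\qquad A^n=\{a_1\cdots a_n:a_i\in A\}.
\]
A group is \emph{virtually solvable} if it has a solvable subgroup of finite index. For $N\ge1$, set
\[
M_N(A)=\max_Z\big|(AA^{-1})^N\cap Z\big|,
\]
where $Z$ ranges over the virtually solvable subgroups of $\Gamma$.

\begin{theorem}\label{thm:product}
For every $d\ge1$ there are constants $N$ and $C$, depending only on $d$, such that
\begin{equation}\label{eq:product}
|BA|\ge\frac{|A|\,|B|}{C\,M_N(A)\log^C(2|A||B|)}.
\end{equation}
In particular, if $|A^2|\le K|A|$, then $(AA^{-1})^N$ contains at least
\[
\frac{|A|}{CK\log^C(2|A|)}
\]
elements of one virtually solvable subgroup. For $d\ge4$ and any fixed $N$, the quantity $|A|/K$ is sharp throughout the range $4\le K\le|A|$.
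\end{theorem}

To state the more general result, define the convolution of finitely supported functions and the \emph{multiplicative energy} by
\[
(h*f)(y)=\sum_{x\in\Gamma}h(x)f(x^{-1}y),\qquad E(B,A)=\|\ind_B*\ind_A\|_2^2.
\]
Thus $E(B,A)$ counts the solutions of $ba=b'a'$ with $a,a'\in A$ and $b,b'\in B$. There are always $|A||B|$ trivial solutions.

\begin{theorem}\label{thm:convolution}
For every $d\ge1$ there are constants $N$ and $C$, depending only on $d$, such that for all complex functions $f$ supported on $A$ and $h$ supported on $B$,
\begin{equation}\label{eq:convolution}
\|h*f\|_2^2\le C\,M_N(A)\log^C(2|A||B|)\,\|h\|_2^2\,\|f\|_2^2.
\end{equation}
In particular,
\begin{equation}\label{eq:energy}
E(B,A)\le C\,M_N(A)\log^C(2|A||B|)\,|A|\,|B|.
\end{equation}
\end{theorem}

Some power of the logarithm is necessary here, by Remark~\ref{rem:log}. As an application, we show that if $M_N(A)$ is small, then the random walk with steps in $A$ spreads almost as fast as it would in a free semigroup.

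\begin{corollary}\label{cor:walk}
Let $\nu$ be the uniform probability measure on $A$, and let $N,C$ be as in Theorem~\ref{thm:convolution}. For every $m\ge1$,
\[
\frac1{|A|^m}\le\frac1{|A^m|}\le\|\nu^{*m}\|_2^2
\le\left(\frac{C\,M_N(A)\,(m\log(2|A|))^C}{|A|}\right)^m.
\]
\end{corollary}

Section~\ref{sec:proofs} contains the proof of Theorem~\ref{thm:convolution}, followed by that of Theorem~\ref{thm:product}. In Section~\ref{sec:walks} we prove Corollary~\ref{cor:walk} and compare \eqref{eq:convolution} with estimates in terms of the radius.

\section{Proof of the Main Result}\label{sec:proofs}

The first three lemmas do not involve a group. Let $\Omega$ be a finite set, and let $T\ne0$ be a symmetric matrix indexed by $\Omega$, with nonnegative entries. All matrix norms are $\ell^2$ operator norms. Put
\[
\Lambda=\|T\|,\qquad\ell=2+\log|\Omega|.
\]
A \emph{walk} of length $n\ge1$ is a tuple $\omega=(x_0,\ldots,x_n)\in\Omega^{n+1}$. Its weight is $\prod_{i=1}^nT(x_{i-1},x_i)$. A \emph{family} is a nonempty set $R$ of walks of a common length $n$. We let $T_R(x,y)$ be the total weight of the walks in $R$ from $x$ to $y$. We call $R$ \emph{$c$-large} if
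\[
n\le c\qquad\text{and}\qquad\|T_R\|\ge\ell^{-c}\Lambda^n.
\]
Since $\ell\ge2$, constant factors can be absorbed by increasing $c$.

\begin{definition}
Let $R'$ and $R$ be families of lengths $n'$ and $n$. A \emph{window} $\pi:R'\to R$ is a map from $R'$ into $R$ of the form
\[
(x_0,\ldots,x_{n'})\longmapsto(x_s,x_{s+\epsilon},\ldots,x_{s+n\epsilon}),
\]
with fixed $s$ and $\epsilon\in\{-1,1\}$. The window \emph{decides} a function $\varphi:R\to\R$ if $\operatorname{sgn}(\varphi\circ\pi)\in\{-1,0,1\}$ is constant on $R'$.
\end{definition}

A composition $\pi\sigma$ of windows is a window. If $\pi$ decides $\varphi$, then so does $\pi\sigma$.

We will use the following case of the Cotlar--Stein lemma \cite[Chapter~VII, \S2]{Stein}. If $\|XY^*\|\le\delta^2$ and $\|X^*Y\|\le\delta^2$, then
\begin{equation}\label{eq:cotlar}
\|X+Y\|\le\max(\|X\|,\|Y\|)+2\delta.
\end{equation}

\begin{lemma}\label{lem:split}
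For every $c$ there is $c'$ with the following property. If $R$ is $c$-large and $t:R\to\R$, then there are $\theta\in\R$ and a $c'$-large family $R'$ for which one of the following holds.
\begin{enumerate}
\item[(i)] $R'\subseteq R$ and $t=\theta$ on $R'$.
\item[(ii)] There are windows $\pi_-,\pi_+:R'\to R$ such that $t\circ\pi_-<\theta<t\circ\pi_+$ on $R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $m=\lceil(c+1)\ell\rceil$ and $\delta=\|T_R\|/(4m)$. Then $|R|\le2^m$. We construct families $R=R_0\supseteq R_1\supseteq\cdots$ with
\[
|t(R_j)|\le2^{m-j}\qquad\text{and}\qquad\|T_{R_j}\|\ge\|T_R\|-2j\delta.
\]
If $t$ is constant on $R_j$, then (i) holds with $R'=R_j$, because $j\le m$ and hence $\|T_{R_j}\|\ge\|T_R\|/2$.

Otherwise, choose $\theta\notin t(R_j)$ so that the sets $R^-=R_j\cap\{t<\theta\}$ and $R^+=R_j\cap\{t>\theta\}$ are nonempty and $t$ takes at most $2^{m-j-1}$ values on each. The matrix $T_{R^-}T_{R^+}^*$ equals $T_{R'}$, where $R'$ consists of the concatenations of a walk in $R^-$ with the reverse of a walk in $R^+$. Similarly, $T_{R^-}^*T_{R^+}$ corresponds to the concatenations in which the first walk is reversed. If either product has norm at least $\delta^2$, then (ii) holds, since
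\[
\delta^2\ge(4m)^{-2}\ell^{-2c}\Lambda^{2n},
\]
where $n$ is the length of $R$. If neither does, then \eqref{eq:cotlar} allows us to take $R_{j+1}$ to be one of $R^-$ and $R^+$. The construction stops after at most $m$ steps.
\end{proof}

For $D\ge0$ and $0<q<1$, let $\mathsf P(D,q)$ denote the following statement.
\begin{quote}
For every $c$ there is $c'=c'(c,D,q)$ such that, given a $c$-large family $R$ and a vector space $V$ of real functions on $R$ with $\dim V\le D$, there are a $c'$-large family $R'$ and a random window $\pi:R'\to R$ which decides each $\varphi\in V$ with probability at least $q$.
\end{quote}
Only the window is random; the family $R'$ is fixed. The constant $c'$ must not depend on $\Omega$ or $T$. The next lemma lets us apply this statement twice in succession.

\begin{lemma}\label{lem:compose}
Assume $\mathsf P(D,q)$. Let $R'$ be $c$-large, let $\pi:R'\to R$ be a random window, and let $V$ be a space of functions on $R$ with $\dim V\le D$. Then there are a $c''$-large family $R''$, where $c''=c''(c,D,q)$, and a random window $\sigma:R''\to R'$, coupled with $\pi$, such that
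\[
\mathbb P(\pi\sigma\text{ decides }\varphi\mid\pi)\ge q\qquad(\varphi\in V).
\]
\end{lemma}

\begin{proof}
Let $\pi_1,\ldots,\pi_s$ be the possible values of $\pi$. Note that $s\le2(c+1)$. Starting from $Q_0=R'$, we construct families $Q_j$ and fixed windows $\tau_j:Q_j\to Q_{j-1}$. At step $j$, apply $\mathsf P(D,q)$ to $Q_{j-1}$ and to the space
\[
\{\varphi\circ\pi_j\tau_1\cdots\tau_{j-1}:\varphi\in V\}.
\]
This gives $Q_j$ and a random window $\sigma_j:Q_j\to Q_{j-1}$, which we take to be independent of $\pi$. Let $\tau_j$ be any one of its values. Finally, set $R''=Q_s$, and on the event $\pi=\pi_j$ define
\[
\sigma=\tau_1\cdots\tau_{j-1}\,\sigma_j\,\tau_{j+1}\cdots\tau_s.
\]
The window $\pi_j\tau_1\cdots\tau_{j-1}\sigma_j$ decides $\varphi$ with probability at least $q$, and further composition preserves this.
\end{proof}

\begin{lemma}\label{lem:signs}
The statement $\mathsf P(D,q)$ holds for every $D\ge0$ and $0<q<1$.
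\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compose}, $\mathsf P(D,q)$ implies $\mathsf P(D,1-(1-q)^2)$. Hence, for each $D$, it is enough to treat one value of $q$. The case $D=0$ is trivial. We assume $\mathsf P(D-1,1/2)$ and prove $\mathsf P(D,1/8)$.

We may suppose that $\dim V=D$. Choose $0\ne u\in V$. One of the subfamilies $\{u>0\}$, $\{u=0\}$, $\{u<0\}$ has a matrix of norm at least $\|T_R\|/3$. Replace $R$ by this subfamily and restrict $V$ to it. If the dimension drops, the induction hypothesis applies. Otherwise $u$ has a constant nonzero sign. Dividing all functions by $u$, we may assume that $1\in V$. This settles the case $D=1$.

If $D\ge2$, choose a nonconstant $t\in V$ and apply Lemma~\ref{lem:split}. In case (i), the restriction of $V$ to $R'$ has dimension at most $D-1$, and we are done. In case (ii), write $\varphi_\pm=\varphi\circ\pi_\pm$ for $\varphi\in V$, and define two functions on $R'$ by
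\[
b_\varphi=\frac{\varphi_+-\varphi_-}{t_+-t_-},\qquad
a_\varphi=\varphi_--b_\varphi\,(t_--\theta).
\]
Then
\begin{equation}\label{eq:megiddo}
\varphi_\pm=a_\varphi+b_\varphi\,(t_\pm-\theta),\qquad t_--\theta<0<t_+-\theta.
\end{equation}
Both $a_\varphi$ and $b_\varphi$ depend linearly on $\varphi$, and $a_{t-\theta}=0$, $b_1=0$. Therefore each of the spaces $\{a_\varphi\}$ and $\{b_\varphi\}$ has dimension at most $D-1$.

Apply $\mathsf P(D-1,1/2)$ to the first space, and then Lemma~\ref{lem:compose} to the second. We obtain a $c'$-large family $R''$, with $c'=c'(c,D)$, and a random window $\sigma:R''\to R'$. For each $\varphi$, with probability at least $1/4$, this window decides both $a_\varphi$ and $b_\varphi$. When this happens, there is a choice of $\pm$ for which the two summands in \eqref{eq:megiddo}, composed with $\sigma$, have constant signs that are not opposite. For this choice, $\pi_\pm\sigma$ decides $\varphi$. Choosing $\pm$ uniformly and independently of $\sigma$ gives probability at least $1/8$.
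\end{proof}

We now turn to groups. Let $G=\SL_d(\R)$. Denote by $\mathcal C_k$ the collection of Boolean combinations of $k$ sets of the form $\{x\in G:P(x)>0\}$, where $P$ is a real polynomial of degree at most $k$ in the matrix entries. For finitely supported probability measures on $G$, set
\[
\|\mu-\mu'\|_{(k)}=\sup_{E\in\mathcal C_k}|\mu(E)-\mu'(E)|.
\]
We write $g\mu$ for the image of $\mu$ under $x\mapsto gx$. Since $\mathcal C_k$ is invariant under left translations, so is $\|\cdot\|_{(k)}$.

\begin{lemma}\label{lem:solvable}
There is $k=k(d)$ such that, for every discrete subgroup $\Gamma\le G$ and every finitely supported probability measure $\mu$ on $G$, the set
\[
\{g\in\Gamma:\|g\mu-\mu\|_{(k)}\le1/k\}
\]
generates a virtually solvable group.
\end{lemma}

The proof uses three known results.
\begin{enumerate}
\item[(a)] A linear group over a field of characteristic zero is virtually solvable or contains a nonabelian free group (Tits \cite{Tits}).
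\item[(b)] There is an open neighborhood $U$ of the identity in $\GL_d(\C)$ such that every discrete group generated by elements of $U$ is nilpotent. The derived length of a solvable subgroup of $\GL_d(\C)$ is bounded in terms of $d$ (Zassenhaus; see \cite[Chapter~VIII]{Raghunathan} and \cite[Chapter~3]{Wehrfritz}).
\item[(c)] Let $\rho$ denote the spectral radius. There are $j_0$ and $C_0$, depending only on $d$, such that every finite set $S$ of $d\times d$ matrices satisfies
\[
\lim_{j\to\infty}\max_{g\in S^j}\|g\|^{1/j}\le C_0\max_{1\le j\le j_0}\max_{g\in S^j}\rho(g)^{1/j}
\]
(Bochi \cite{Bochi}).
\end{enumerate}
For finite $S\subseteq G$, let $L(S)$ be the maximum of $2$ and the numbers $\rho(g)$ with $g\in S^j$, $j\le j_0$. By (c), the formula $\sup_{j\ge0}\max_{g\in S^j}(2C_0L(S))^{-j}\|gv\|$ defines a norm on $\R^d$. Each element of $S$ expands this norm by at most $2C_0L(S)$. By John's ellipsoid theorem, there is therefore $t\in\GL_d(\R)$ with
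\begin{equation}\label{eq:conjugate}
\|t^{-1}st\|\le2\sqrt d\,C_0L(S)\qquad(s\in S).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:solvable}]
Suppose that for every $k$ there is a counterexample $(\Gamma_k,\mu_k)$, and let $\Sigma_k$ be the corresponding subset of $\Gamma_k$.

\smallskip\noindent\emph{Step 1: a free group with an invariant measure.}
Fix a nonprincipal ultrafilter on the indices $k$. Let $\uR$ and $\uC$ be the ultrapowers of $\R$ and $\C$, and let $\Sigma\subseteq\SL_d(\uR)$ be the ultraproduct of the sets $\Sigma_k$. Let $\mathcal B$ be the $\sigma$-algebra on $\SL_d(\uR)$ generated by the sets $\{P>0\}$, where $P$ is a polynomial over $\uR$. The Loeb measure \cite{Loeb} associated with $(\mu_k)$ restricts to a countably additive probability measure $\mu$ on $\mathcal B$.

A finite Boolean combination $E$ of the generating sets is an ultraproduct of sets in one fixed class $\mathcal C_{k_0}$. Thus $\mu(g^{-1}E)=\mu(E)$ for $g\in\Sigma$. By uniqueness of extension, the group $\langle\Sigma\rangle$ preserves $\mu$ on $\mathcal B$.

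If $\langle\Sigma\rangle$ were virtually solvable, then by the Lie--Kolchin theorem it would preserve a finite nonempty set of complete flags in $\uC^d$. By \L o\'s's theorem, for almost all $k$ the set $\Sigma_k$ would preserve a finite nonempty set of complete flags in $\C^d$. It would then generate a virtually solvable group, contrary to assumption. Hence, by (a), $\langle\Sigma\rangle$ contains a free group $F$ of rank two.

\smallskip\noindent\emph{Step 2: choice of a scale.}
For $L\in\uR$ with $L\ge2$, consider the valuation ring
\[
\OO_L=\{z\in\uC:|z|\le L^j\text{ for some }j\in\mathbb N\}.
\]
These rings are totally ordered by inclusion. Let $H\le F$ have a finite symmetric generating set $S$, and put $\OO(H)=\OO_{L(S)}$. Inequality \eqref{eq:conjugate} transfers to $\uR$, so an element of $\GL_d(\uR)$ conjugates $H$ into $\SL_d(\OO(H))$. Consequently, $\OO(H)$ is the smallest ring $\OO_L$ containing all eigenvalues of all elements of $H$. In particular, it is independent of $S$ and increases with $H$.

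Only finitely many rings $\OO(H)$ occur. Indeed, each is either $\OO_2$ or $\OO_{|\lambda|}$ for an eigenvalue $\lambda$ of an element of $F$. Suppose that
\[
\OO_2\subsetneq\OO_{|\lambda_1|}\subsetneq\cdots\subsetneq\OO_{|\lambda_s|}.
\]
Then $|\lambda_1|$ exceeds every integer, and $|\lambda_{i+1}|$ exceeds every power of $|\lambda_i|$. In any nonzero integer polynomial evaluated at $(\lambda_1,\ldots,\lambda_s)$, one monomial dominates the sum of the others. So the $\lambda_i$ are algebraically independent over $\mathbb Q$. They are algebraic over the field generated by the entries of two matrices, and hence $s\le2d^2$.

Choose a nonabelian finitely generated $H\le F$ for which $\OO(H)=\OO_L$ is minimal. If this ring is $\OO_2$, take $L=2$. After conjugating the groups $\Gamma_k$ and the measures $\mu_k$, we may assume that $H\le\SL_d(\OO_L)$. Let $\KK$ be the residue field of $\OO_L$, and denote reduction by a bar. This field is algebraically closed, and
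\[
|\bar z|_{\KK}=\operatorname{st}\big(|z|^{1/\log L}\big)
\]
is an absolute value on it, where $\operatorname{st}$ denotes the standard part. For $L=2$, we have $\KK=\C$ with its usual absolute value.

\smallskip\noindent\emph{Step 3: eigenvalues of different sizes exist.}
We claim that every nonabelian finitely generated $H'\le H$ contains an element $g$ such that $\bar g$ has an eigenvalue of absolute value different from $1$.

Suppose first that $L$ is infinite. By minimality, $\OO(H')=\OO_L$. Some element of $H'$ therefore has an eigenvalue $\lambda$ with $|\lambda|^j\ge L$ for an integer $j\ge1$. Then $|\bar\lambda|_{\KK}\ge2^{1/j}$.

Now let $L=2$, and suppose that all eigenvalues in $\overline{H'}\le\SL_d(\C)$ have modulus $1$. Put this group in block triangular form with irreducible diagonal blocks. By Burnside's theorem each block group spans the full matrix algebra. Its traces are bounded, so it is relatively compact. Choose noncommuting $a,b\in H'$. There are positive integers $p,q$ for which the diagonal blocks of $\bar a^p$ and $\bar b^q$ are arbitrarily close to the identity. Conjugation by a diagonal matrix then makes their other blocks arbitrarily small. Thus one matrix conjugates both $\bar a^p$ and $\bar b^q$ into $U$.

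Represent $a,b$ by sequences $a_k,b_k\in\Gamma_k$. By (b), for almost all $k$ the group $\langle a_k^p,b_k^q\rangle$ is solvable of bounded derived length. Hence $\langle a^p,b^q\rangle$ is solvable. This is impossible for noncommuting elements $a,b$ of a free group, and the claim follows.

\smallskip\noindent\emph{Step 4: the invariant measure excludes such eigenvalues.}
Let $H_0\le H$ be a subgroup of finite index such that $\overline{H_0}$ has connected Zariski closure. Let $V=V_2/V_1$ be a composition factor of the $H_0$-module $\KK^d$. We construct an equivariant map from $\SL_d(\uR)$ to the lines in $V$.

Let $\kappa(x)$ be the orthogonal matrix obtained from the columns of $x$ by the Gram--Schmidt process. It belongs to $\SL_d(\OO_L)$. Let $E_j(x)\subseteq\KK^d$ be the span of the first $j$ columns of $\overline{\kappa(x)}$. For $g\in H_0$, the matrix $\kappa(gx)^{-1}g\kappa(x)$ is upper triangular and lies in $\SL_d(\OO_L)$. Hence $E_j(gx)=\bar gE_j(x)$. The images of $E_j(x)\cap V_2$ in $V$ increase from $0$ to $V$, gaining at most one dimension at each step. Exactly one line $\mathsf l(x)$ occurs among them, and
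\[
\mathsf l(gx)=\bar g\,\mathsf l(x)\qquad(g\in H_0).
\]

The map $\kappa$ is semialgebraic. So $x\mapsto|P(\overline{\kappa(x)})|_{\KK}$ is $\mathcal B$-measurable for every polynomial $P$ over $\KK$. By Gaussian elimination, $\SL_d(\uR)$ splits into finitely many measurable pieces, on each of which $\mathsf l(x)$ is spanned by a vector $v(x)$ that is polynomial in $\overline{\kappa(x)}$. Thus $|\phi(v(x))|_{\KK}$ is measurable for every linear form $\phi$ on $V$.

Define the mass of a subspace $V'\subseteq V$ to be $\mu\{x:\mathsf l(x)\subseteq V'\}$. Consider the subspaces of least dimension among those of positive mass. Any two distinct ones have an intersection of mass zero. Their largest mass is therefore attained, by finitely many of them, and $H_0$ permutes these. By connectedness each is invariant, and so equals $V$. We conclude that every proper subspace has mass zero.

Suppose that some $g\in H_0$ has eigenvalues of different absolute values on $V$. Write $V=V_+\oplus V_-$, where $V_+$ is the sum of the generalized eigenspaces for the largest absolute value, and $V_-$ is the sum of the others. With any fixed coordinate norm, the ratio
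\[
\psi(x)=\frac{\|v(x)_+\|}{\|v(x)_-\|}
\]
lies in $(0,\infty)$ almost everywhere. By equivariance, $\psi(g^jx)\to\infty$ almost everywhere. This is impossible, since each function $\psi(g^jx)$ has the same distribution as $\psi$.

An element of $[H_0,H_0]$ has determinant $1$ on each composition factor. It follows that all eigenvalues of its reduction have absolute value $1$. But $[H_0,H_0]$ contains a nonabelian finitely generated subgroup, which contradicts Step~3.
\end{proof}

The last lemma bounds the matrix of a family whose walks are nearly determined by their increments. For a walk $\omega$ in $\Gamma$, write $g\omega=(gx_0,\ldots,gx_n)$.

\begin{lemma}\label{lem:count}
Let $f\ge0$ be a symmetric function supported on a finite symmetric set $S\subseteq\Gamma$. Let $\Omega\subseteq\Gamma$ be finite, and take $T(x,y)=f(x^{-1}y)$. Let $W$ be a family of length $n$, and let $Z\le\Gamma$ be a subgroup such that $g\in Z$ whenever $\omega$ and $g\omega$ both belong to $W$. Then
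\[
\|T_W\|^2\le\|f^{*n}\|_2^2\ \max_{x\in\Gamma}|S^{2n}\cap x^{-1}Zx|.
\]
\end{lemma}

\begin{proof}
Denote the maximum by $M$. For a coset $\alpha\in Z\backslash\Gamma$ and $\gamma\in\Gamma$, set
\[
F_\alpha(\gamma)=\sum f(s_1)\cdots f(s_n).
\]
The sum is over the tuples $(s_1,\ldots,s_n)$ with product $\gamma$ which occur as the increments $x_{i-1}^{-1}x_i$ of some walk in $W$ starting in $\alpha$. Two walks with the same increments are left translates of each other. By hypothesis, each tuple is therefore counted for at most one $\alpha$. Thus
\[
T_W(x,x\gamma)\le F_{Zx}(\gamma),\qquad\sum_\alpha F_\alpha(\gamma)\le f^{*n}(\gamma).
\]

Let $\xi,\eta\ge0$ be functions on $\Omega$, extended by zero. Write $\xi_\alpha=\|\xi\ind_\alpha\|_2$ and $\eta_\alpha=\|\eta\ind_\alpha\|_2$. Two applications of Cauchy--Schwarz give
\begin{align*}
\langle T_W\eta,\xi\rangle
&\le\sum_\alpha\sum_{\gamma\in S^n}F_\alpha(\gamma)\sum_{x\in\alpha}\xi(x)\eta(x\gamma)
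\le\sum_\alpha\sum_{\gamma\in S^n}F_\alpha(\gamma)\,\xi_\alpha\eta_{\alpha\gamma}\\
&\le\|f^{*n}\|_2\bigg(\sum_{\alpha,\beta}\xi_\alpha^2\eta_\beta^2\,
\big|\{\gamma\in S^n:\alpha\gamma=\beta\}\big|\bigg)^{1/2}.
\end{align*}
If $Zx\gamma=Zx\gamma'$ with $\gamma,\gamma'\in S^n$, then $\gamma'\gamma^{-1}\in S^{2n}\cap x^{-1}Zx$. So the last cardinality is at most $M$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convolution}]
The map $g\mapsto\operatorname{diag}(g,(\det g)^{-1})$ embeds $\GL_d(\R)$ as a closed subgroup of $\SL_{d+1}(\R)$. We may therefore assume that $\Gamma\le\SL_d(\R)$. We may also assume that $f$ and $h$ are nonnegative and nonzero.

Fix $a_0\in A$, and set
\[
S=Aa_0^{-1}\cup a_0A^{-1},\qquad f_1(x)=f(xa_0)+f(x^{-1}a_0).
\]
The set $S\subseteq AA^{-1}$ is symmetric and contains the identity $e$. The function $f_1$ is symmetric and supported on $S$. Moreover,
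\begin{equation}\label{eq:symmetrize}
\|f_1\|_2\le2\|f\|_2,\qquad\|h*f\|_2\le\|h*f_1\|_2.
\end{equation}

Let $k$ be given by Lemma~\ref{lem:solvable}. Let $D$ be the dimension of the space of polynomials of degree at most $k$ in $d^2$ variables, and let $q=1-1/(2k^2)$. Choose an integer $n_0\ge c'(1,D,q)$, using Lemma~\ref{lem:signs}, and put $N=2n_0$. All these numbers depend only on $d$. Take
\[
\Omega=BS\cup S^{n_0},\qquad T(x,y)=f_1(x^{-1}y).
\]
Then $\ell\le(n_0+3)\log(2|A||B|)$. Since $B\subseteq BS\subseteq\Omega$,
\begin{equation}\label{eq:compress}
\|h*f_1\|_2\le\Lambda\|h\|_2.
\end{equation}
Since $S^{n_0}\subseteq\Omega$, we have $f_1^{*n}=T^{n-1}f_1$ for $1\le n\le n_0$. Hence
\begin{equation}\label{eq:powers}
\|f_1^{*n}\|_2\le\Lambda^{n-1}\|f_1\|_2\qquad(1\le n\le n_0).
\end{equation}

The family $R=\Omega^2$ of all walks of length one is $1$-large. Apply Lemma~\ref{lem:signs} to $R$ and the functions $(x_0,x_1)\mapsto P(x_0)$ with $\deg P\le k$. We obtain a family $W$ of length $n\le n_0$, with
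\begin{equation}\label{eq:large}
\|T_W\|\ge\ell^{-n_0}\Lambda^n,
\end{equation}
and a random window. Let $s\in\{0,\ldots,n\}$ be the starting time of this window. For each $P$, with probability at least $q$, the sign of $P(x_s)$ is the same for all walks in $W$.

For $\omega=(x_0,\ldots,x_n)\in W$, let $\mu_\omega$ be the distribution of $x_s$. A set $E\in\mathcal C_k$ involves $k$ polynomials. So, with probability at least $1-1/(2k)$, the value $\ind_E(x_s)$ is the same for all walks in $W$. It follows that
\[
\|\mu_\omega-\mu_{\omega'}\|_{(k)}\le\frac1{2k}\qquad(\omega,\omega'\in W).
\]
Fix $\omega_0\in W$ and put $\mu=\mu_{\omega_0}$. If $\omega$ and $g\omega$ belong to $W$, then $g\mu_\omega=\mu_{g\omega}$, and hence
\[
\|g\mu-\mu\|_{(k)}\le\|g\mu-g\mu_\omega\|_{(k)}+\|\mu_{g\omega}-\mu\|_{(k)}\le\frac1k.
\]
By Lemma~\ref{lem:solvable}, all such $g$ lie in one virtually solvable group $Z$. Its conjugates are virtually solvable too, and $S^{2n}\subseteq(AA^{-1})^N$. Combining \eqref{eq:large}, Lemma~\ref{lem:count} and \eqref{eq:powers}, we get
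\[
\ell^{-n_0}\Lambda^n\le\|T_W\|\le M_N(A)^{1/2}\Lambda^{n-1}\|f_1\|_2.
\]
Thus $\Lambda\le\ell^{n_0}M_N(A)^{1/2}\|f_1\|_2$. Together with \eqref{eq:symmetrize} and \eqref{eq:compress}, this proves \eqref{eq:convolution}. Taking $f=\ind_A$ and $h=\ind_B$ gives \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
The function $\ind_B*\ind_A$ is supported on $BA$ and has sum $|A||B|$. By Cauchy--Schwarz,
\[
|A|^2|B|^2\le|BA|\,E(B,A).
\]
So \eqref{eq:energy} implies \eqref{eq:product}. The second assertion is the case $B=A$, after increasing $C$.

For sharpness, fix integers $r,p\ge1$. Let $F$ be the free group on the letters $a_1,b_1,\ldots,a_r,b_r$. The group $F\times\Z$ embeds in $\SL_2(\Z)\times\SL_2(\Z)\le\SL_4(\Z)$. Define
\[
X=\{a_1,b_1\}\{a_2,b_2\}\cdots\{a_r,b_r\},\qquad I=\{1,\ldots,p\},\qquad A=X\times I.
\]
Then $|A|=2^rp$, and $|A^2|\le K|A|$ with $K=2^{r+1}$.

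For each $i$, the reduced word of an element of $(XX^{-1})^N$ has at most $2N$ letters with index $i$. If $g\in F$ is nontrivial, its cyclic reduction contains a letter of some index $i$. The reduced word of $g^j$ then contains at least $|j|$ such letters. Hence a cyclic subgroup of $F$ has at most $4N+1$ elements in $(XX^{-1})^N$. A virtually solvable subgroup of $F\times\Z$ has cyclic image in $F$. Therefore
\begin{equation}\label{eq:example}
M_N(A)\le(4N+1)(2Np+1)\le15N^2p=30N^2\,\frac{|A|}{K}.
\end{equation}
As $r$ and $p$ vary, these examples cover the stated range up to constant factors.
\end{proof}

\begin{remark}\label{rem:log}
The same example shows that \eqref{eq:energy} fails without the logarithm. For $1\le j\le r$, there are $2^j4^{r-j}$ pairs $(x,y)\in X\times X$ whose first difference is in position $j$. For each of them, $x^{-1}y$ has $2^{j-1}$ representations. Thus $E(X^{-1},X)\ge r4^r/2$. The additive energy of $I$ is at least $p^3/2$. By \eqref{eq:example},
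\[
E(A^{-1},A)\ge\frac{rp}{4}\,|A|^2\ge\frac{r}{60N^2}\,M_N(A)\,|A|^2.
\]
For $p=1$ we have $r=\log|A|$.
\end{remark}

\begin{remark}\label{rem:scope}
Discreteness is used only in Step~3 of the proof of Lemma~\ref{lem:solvable}. Since that lemma is proved by an ultraproduct argument, we obtain no explicit values for $N$ and $C$. Also, our theorems find the solvable structure in a bounded power of $AA^{-1}$. We do not prove that $A$ itself has $|A|/K$ elements in a coset of a virtually solvable subgroup, even up to logarithms. In particular, our results do not contain the covering theorems of \cite{BGT,PS} or the triple product estimates of \cite{Razborov,Safin,DS}.
\end{remark}

\section{Random walks and balls in lattices}\label{sec:walks}

The set $B$ enters \eqref{eq:convolution} only through $\log|B|$. The inequality can therefore be iterated without increasing $N$.

\begin{proof}[Proof of Corollary~\ref{cor:walk}]
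The first inequality is immediate, and the second follows from Cauchy--Schwarz. For $0\le j<m$, apply Theorem~\ref{thm:convolution} with $f=\nu$, $h=\nu^{*j}$ and $B=A^j$, where $A^0=\{e\}$. We have $\|\nu\|_2^2=1/|A|$ and $\log(2|A||B|)\le m\log(2|A|)$. Hence
\[
\|\nu^{*(j+1)}\|_2^2\le\frac{C\,M_N(A)\,(m\log(2|A|))^C}{|A|}\,\|\nu^{*j}\|_2^2.
\]
Multiplying these inequalities gives the upper bound.
\end{proof}

\begin{remark}[Dependence on the radius]
For comparison with \cite{Lafforgue,MTY}, we record what \eqref{eq:convolution} says about word balls $B_r$. Let $\Gamma$ be a cocompact lattice in a connected semisimple linear Lie group, with symmetric space $\mathcal X$ and base point $o$. Every virtually solvable $Z\le\Gamma$ preserves a flat in $\mathcal X$, possibly a point \cite[II.7.2 and II.7.8]{BH}. If $y$ is the projection of $o$ onto this flat, then $\operatorname{dist}(y,gy)\le\operatorname{dist}(o,go)$ for $g\in Z$. The number of elements of $\Gamma$ sending a given point into a given unit ball is uniformly bounded. Counting unit balls in the flat gives
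\[
M_N(B_r)\le C_\Gamma(1+r)^{\dim\mathcal X}.
\]
Since $\log|B_r|=O(r)$, the constant in \eqref{eq:convolution} is polynomial in $r$ for $A,B\subseteq B_r$. By \cite[Lemma~2.1]{MTY}, convolution by a function supported in $B_r$ retains a fixed fraction of its norm on a ball of radius $O(r)$. So in this special case \eqref{eq:convolution} yields the rapid decay inequality.
\end{remark}

\end{document}
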